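\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tQ}{\widetilde{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
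\allowdisplaybreaks

\title{Matching random inhomogeneous graphs\\ with constant noise and logarithmic degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two correlated random graphs with arbitrary unknown edge probabilities, assumed only to be bounded away from $1$. We give a polynomial-time algorithm that exactly recovers the latent vertex correspondence when every expected degree is at least $C\log n$ and the noise is at most a small constant. Both conditions are optimal up to constant factors. The previous guarantee in this generality, due to Ding, Fei and Wang, requires expected degrees $\Omega(\log^2 n)$ and noise $O(\log^{-2}n)$.
\end{abstract}

\section{Introduction}

This paper concerns exact recovery of the hidden matching in the following model of Ding, Fei and Wang \cite{DFW}, in which every pair of vertices has its own edge probability and its own noise level.

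\begin{definition}\label{def:model}
Let $G,H$ be random simple graphs on $[n]$, identified with their adjacency matrices. The pair $(G,H)$ follows an \emph{$(\alpha,d,\delta)$-edge-correlated distribution} if:
\begin{itemize}[itemsep=0pt]
\item the vectors $(G_{ij},H_{ij})$, $i<j$, are independent;
\item $\PP[G_{ij}=1]=\PP[H_{ij}=1]=p_{ij}$ for some $p_{ij}\in[0,1-\alpha]$;
\item $\PP[G_{ij}=1,H_{ij}=0]=\PP[G_{ij}=0,H_{ij}=1]=p_{ij}\delta_{ij}$ for some $\delta_{ij}\in[0,\delta]$;
\item every expected degree $d_i=\sum_j p_{ij}$ is at least $d$.
\end{itemize}
\end{definition}

\begin{example}
The definition covers correlated Erd\H{o}s--R\'enyi graphs, stochastic block models with any number of blocks, and Chung--Lu graphs. It also covers disjoint unions of dense graphs on $C\log n$ vertices, bipartite graphs with $C\log n$ vertices on one side, and graphs in which the $C\log n$ neighbors of a vertex have degrees of $\Theta(\log n)$ different orders of magnitude.
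\end{example}

The main theorem of \cite{DFW} recovers the matching efficiently when $d\ge C\log^2n$ and $\delta\le c\log^{-2}n$. Its authors suggested that constant correlation might suffice in the same generality. We prove that it does, and we lower the degree requirement to its optimal order at the same time. Write $\mathfrak S_n$ for the set of permutations of $[n]$.

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1)$ there are constants $c_1,c_2>0$ such that, if $(G,H)$ follows an $(\alpha,c_1\log n,c_2)$-edge-correlated distribution, then
\[
\PP\Big[\mathcal A\big(G,(H_{\pi^{-1}(i),\pi^{-1}(j)})_{i,j\in[n]}\big)=\pi\text{ for all }\pi\in\mathfrak S_n\Big]\ge 1-O(n^{-10}).
\]
Here $\mathcal A$ is Algorithm~\ref{alg}. It is deterministic, uses no parameter of the model other than $\alpha$, and runs in time $n^{O(1)}$ with an absolute exponent.
\end{theorem}

\begin{remark}
Neither condition can be improved by more than a constant factor, even with unlimited computation. An Erd\H{o}s--R\'enyi graph with expected degree $\frac12\log n$ has many isolated vertices, which cannot be told apart. If $p_{ij}\equiv1-\alpha$ and $\delta_{ij}\equiv\alpha$, then $G$ and $H$ are independent. We do not determine the best constants: our $c_2$ is small. Our algorithm solves semidefinite programs and is much slower than the cubic algorithm of \cite{DFW}.
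\end{remark}

\subsection{Backgrounds and related works}

For correlated Erd\H{o}s--R\'enyi graphs, Ding, Ma, Wu and Xu \cite{DMWX} introduced degree profiles, which tolerate noise of order $\log^{-2}n$. Mao, Rudelson and Tikhomirov \cite{MRT} first achieved exact recovery in polynomial time at small constant noise. Mao, Wu, Xu and Yu \cite{MWXY} reached every correlation above the square root of Otter's constant; see \cite{CWY} for a recent near-quadratic algorithm. For polynomially large degrees, Ding and Li \cite{DL} allow any constant correlation. In sparse graphs there is low-degree evidence that Otter's threshold cannot be crossed efficiently \cite{DDL}. One therefore does not expect Theorem~\ref{thm:main} to extend to every constant correlation.

Constant correlation has also been reached in some structured models, including stochastic block models \cite{YSC,CR} and dense high-dimensional geometric graphs \cite{HJLL}. These results use the specific form of the model. R\'acz and Sridhar \cite{RS} give information-theoretic conditions for inhomogeneous graphs, through an estimator that is not known to be efficient. For the full class of Definition~\ref{def:model} we know of no efficient guarantee beyond that of \cite{DFW}.

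Our algorithm is a convex relaxation. The guarantees for relaxations over $n\times n$ matrices in \cite{FMWX,MVVW} need vanishing noise. We use instead a version of the lifted semidefinite relaxation of the quadratic assignment problem \cite{ZKRW}. Our last step, which counts matched neighbors, is standard in seeded matching \cite{YG}.

\subsection{Comparison with the degree profile algorithm}

From \cite{DFW} we keep the square-root transformation, which gives a count fluctuations of constant order whatever its mean. The algorithm of \cite{DFW} then compares one signature per vertex. At constant noise such a signature separates far too few vertices, so we look for a whole consistent matching at once.

\underline{Degrees as colors.} We only allow $a$ to be matched to $b$ when the square roots of their degrees are close. In the analysis this acts like a random coloring with a large constant number $K$ of colors. The coloring gains a factor $K^{-1/2}$ in an operator norm. This is enough to show that our relaxation puts almost no mass on fake pairs.

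\underline{Unknown means.} We cannot center the adjacency matrices, so the matrices in the proof may have large singular values. The orthogonality constraints of the relaxation let us pay for these through row norms only. The $p_{ij}$ enter the proof, but not the program.

\underline{Unequal degrees.} Operator norms lose too much on edges whose ends have very different degrees. We therefore work with paths $a-i-a'$ in which $d_a$ and $d_{a'}$ have the same dyadic scale and $d_i$ is not larger, and we compare codegrees. If many pairs of neighbors of $i$ have large codegree, a small program on the neighborhood of $i$ rejects every fake partner of $i$. The remaining vertices are handled by one global program. Both arguments are instances of Proposition~\ref{prop:key}.

\underline{Logarithmic degrees.} To reach degrees of order $\log n$ we need a norm bound without logarithmic losses for a matrix that is quadratic in independent signs. This is Lemma~\ref{lem:norm}.

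\subsection{Notations}

We write $X_a$ and $Y_a$ for the degrees of $a$ in $G$ and $H$. For a graph $\Gamma$, let $N_\Gamma(a)$ be the neighborhood of $a$ and let $Q^\Gamma_{aa'}=\sum_j\Gamma_{ja}\Gamma_{ja'}$ be the codegree. A pair $(a,b)$ is \emph{true} if $a=b$ and \emph{fake} otherwise. A \emph{scale} is an integer $s\in[0,\log_2n]$. Matrix norms are operator norms. Constants implied by $\lesssim$ are absolute, $n$ is large, and ``with high probability'' means with probability $1-O(n^{-10})$.

We fix positive rational constants in the order
\[
\alpha\gg\varepsilon\gg\eta\gg\zeta\gg 1/L\gg 1/c_1,\ c_2,
\]
each sufficiently small in terms of the earlier ones, and we set $d=c_1\log n$ and $\delta=c_2$.

\section{Algorithm for Graph Matching}

\subsection{Pseudo-Matchings}

\begin{definition}
Let $\mathcal N\subset[n]^2$. A \emph{pseudo-matching} on $\mathcal N$ is a positive semidefinite matrix $Z=(Z_{ab,a'b'})$ indexed by $\mathcal N$, with nonnegative entries, whose diagonal entries $Z_{ab}:=Z_{ab,ab}$ satisfy
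\begin{equation}\label{eq:pm}
\sum_{b'}Z_{ab,vb'}\le Z_{ab},\qquad \sum_{a'}Z_{ab,a'v}\le Z_{ab},\qquad \sum_{b'}Z_{vb'}\le1
\qquad\text{for all }(a,b)\in\mathcal N,\ v\in[n].
\end{equation}
Entries with an index outside $\mathcal N$ are read as zero. The \emph{marginals} of $Z$ are $z_a=\sum_bZ_{ab}$ and $y_{aa'}=\sum_{b,b'}Z_{ab,a'b'}$.
\end{definition}

If $x$ is the indicator vector of a partial matching, then $xx^{\top}$ is a pseudo-matching. Principal submatrices of pseudo-matchings are pseudo-matchings. Taking $v=a$ and $v=b$ in \eqref{eq:pm} gives
\begin{equation}\label{eq:orth}
Z_{ab,ab'}=0\quad(b\ne b'),\qquad Z_{ab,a'b}=0\quad(a\ne a').
\end{equation}
The matrix $y$ is positive semidefinite, $y_{aa}=z_a$, and $0\le y_{aa'}\le z_a\le1$.

\subsection{The Distance Function}

Let
\[
\cM_0=\big\{(a,b):|\sqrt{X_a}-\sqrt{Y_b}|\le\zeta\big\},\qquad W_s=\{a:2^{s-1}\le X_a<2^{s+2}\}.
\]
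Call $(a,b)$ and $(a',b')$ \emph{consistent} if $\big|(Q^G_{aa'})^{1/2}-(Q^H_{bb'})^{1/2}\big|\le\zeta$. The \emph{defect} of a pseudo-matching $Z$ on a vertex set $A$ is the following sum of nonnegative terms over ordered pairs:
\[
\Delta(Z,A)=\sum_{a\ne a'\in A}\Big(1-\sum_{b,b'}Z_{ab,a'b'}\one\{(a,b),(a',b')\text{ consistent}\}\Big).
\]
For $i,k\in[n]$ and a scale $s$, let $\Delta_s(i,k)$ be the minimum of $\Delta(Z,N_G(i)\cap W_s)$ over all pseudo-matchings $Z$ on $\cM_0\cap\big((N_G(i)\cap W_s)\times N_H(k)\big)$. Define
\[
D(i,k)=\sum_s\sqrt{\Delta_s(i,k)},\qquad \cM=\{(i,k)\in\cM_0:D(i,k)\le\zeta X_i\}.
\]

\subsection{The Algorithm}

The global program uses codegrees in which the common neighbors $j$ are sorted into layers, roughly by how many neighbors $j$ has at scale $s$. Let $\psi$ equal $1$ on $[1/5,9]$, vanish outside $(1/8,16)$, and interpolate linearly in between. For a scale $s$ and an integer $0\le r\le s+3$, put
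\[
M^G_{j,s}=L+2^{-s}X_j^2+\sum_aG_{ja}\psi(2^{-s}X_a)^2,\qquad
Q^{G,s,r}_{aa'}=\sum_j\psi(2^{-r}M^G_{j,s})^2G_{ja}G_{ja'}.
\]
Define $M^H_{j,s}$ and $Q^{H,s,r}$ from $H$ and $Y$ in the same way. Let
\[
\cost(ab,a'b')=\sum_{s:\,a,a'\in W_s}\ \sum_{r=0}^{s+3}2^{-r}\Big(Q^{G,s,r}_{aa'}\wedge\eta2^r-Q^{H,s,r}_{bb'}\wedge\eta2^r\Big)^2 .
\]
Let $\cK$ be the set of pseudo-matchings $Z$ on $\cM$ such that, for every $(a,b)\in\cM$,
\begin{align}
\sum_{a',b'}G_{aa'}H_{bb'}Z_{ab,a'b'}&\ge(1-\alpha^2/10)X_aZ_{ab}-n^{-5},\label{eq:edge}\\
\sum_{a'\ne a}\sum_{b'}\cost(ab,a'b')Z_{ab,a'b'}&\le\sqrt\eta\,X_aZ_{ab}+n^{-5}.\label{eq:cost}
\end{align}

\begin{algorithm}[H]
\DontPrintSemicolon
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\caption{Matching by semidefinite programming}\label{alg}
\Input{Graphs $G$ and $H$ on $[n]$}
\Output{A map $\widehat\pi:[n]\to[n]$}
Compute the distances $D(i,k)$ and the set $\cM$\;
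Compute $\mathcal S=\{(a,b)\in\cM:\max_{Z\in\cK}Z_{ab}\ge1/2\}$\;
For each $i$, let $\widehat\pi(i)$ be a vertex $k$ maximizing $\sum_{(a,b)\in\mathcal S}G_{ia}H_{kb}$\;
\end{algorithm}

\subsection{Time Complexity}\label{sec:time}

The algorithm solves $O(n^2\log n)$ semidefinite programs, each of dimension at most $n^2$ and with rational data of polynomial size. We work in the space of symmetric matrices satisfying \eqref{eq:orth}. Consider the matrix in this space with diagonal entries $n^{-8}$ and all other free entries $n^{-10}$. It is diagonally dominant, and a ball of radius $n^{-O(1)}$ around it is feasible. The feasible sets are also bounded. Hence the ellipsoid method \cite{GLS} finds each optimal value within $1/n$ in polynomial time.

This precision suffices. All we use about $\cM\subset\cM_0$ is that it contains the pairs of $\cM_0$ with $D(i,k)\le\zeta X_i-1$ and no pair with $D(i,k)\ge\zeta X_i+1$. All we use about $\mathcal S$ is that it contains the pairs whose maximum is $1$ and no pair whose maximum is at most $1/n$.

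\subsection{Pre-Analysis of the Algorithm}

Relabelling $H$ only relabels the programs above. We may therefore take $\pi=\mathrm{id}$ and assume that $(G,H)$ follows an $(\alpha,d,\delta)$-edge-correlated distribution. The theorem reduces to two lemmas. Both hold simultaneously for all choices of $\cM$ allowed in Section~\ref{sec:time}.

\begin{lemma}[Fake pairs]\label{lem:fake}
With high probability, every $Z\in\cK$ satisfies $\sum_{a\ne b}Z_{ab}\le1/n$, and $|N_G(i)\setminus N_H(k)|\ge\alpha^2X_i/5>0$ for all $i\ne k$.
\end{lemma}

\begin{lemma}[True pairs]\label{lem:true}
With high probability there is a set $I\subset[n]$ such that the pseudo-matching of $\{(a,a):a\in I\}$ belongs to $\cK$, and $|N_G(v)\cap N_H(v)\cap I|\ge(1-\alpha^2/10)X_v$ for all $v\in[n]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the two lemmas, $\mathcal S$ contains no fake pair and contains $(a,a)$ for every $a\in I$. The score in line 3 is then at least $(1-\alpha^2/10)X_i$ for $k=i$, and at most $(1-\alpha^2/5)X_i$ for $k\ne i$.
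\end{proof}

\subsection{Typical Events}

The following deterministic objects approximate those used by the algorithm:
\begin{gather*}
T_s=\{a:2^s\le d_a<2^{s+1}\},\qquad U_s=\{a:2^{s-2}\le d_a<2^{s+3}\},\\
m_{j,s}=L+2^{-s}d_j^2+\sum_ap_{ja}\psi(2^{-s}d_a)^2 .
\end{gather*}
Each vertex lies in at most five sets $U_s$, and $m_{j,s}\ge\sum_{a\in U_s}p_{ja}$. For a graph $\Gamma$ put
\[
\tQ^{\Gamma,s,r}_{aa'}=\sum_j\psi(2^{-r}m_{j,s})^2\Gamma_{ja}\Gamma_{ja'}.
\]
A scale $s$ is \emph{upward for $j$} if $d_j<2^{s+1}$. Since $\psi(2^{-s}d_a)\neq0$ for at most seven $s$, and $L(1+\log_2n)\le d$, we have
\begin{equation}\label{eq:upward}
m_{j,s}\le4d_j<2^{s+3}\quad\text{for $s$ upward for $j$},\qquad \sum_{s\text{ upward for }j}m_{j,s}\le12d_j .
\end{equation}

Next we expose fair coins inside $G$.

\begin{definition}[Types]\label{def:types}
Let $p'_e=p_e\wedge(1-p_e)\ge\alpha p_e$. Independently, each pair $e$ of vertices is a \emph{test} pair with probability $p'_e$, a \emph{spare} pair with probability $p'_e$, \emph{frozen at $1$} with probability $p_e-p'_e$, and \emph{frozen at $0$} otherwise. For a frozen pair, $G_e$ is its frozen value. For a test or spare pair, $G_e$ is a fair coin. Finally, $H_e$ is drawn from its conditional law given $G_e$. Let $\hG\supset G$ be the graph of pairs that are not frozen at $0$.
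\end{definition}

This generates $(G,H)$ with the correct law. We have $\PP[\hG_e=1]\le2p_e$ and $\PP[e\text{ is a test pair}\mid\hG_e=1]\ge\alpha/2$.

\begin{lemma}\label{lem:typical}
With high probability the following hold for all $\Gamma\in\{G,H,G\vee H,\hG\}$, all vertices and all scales. Sums over $r$ run from $0$ to $s+3$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item $X_v,Y_v\in[0.9d_v,1.1d_v]$ and $|N_\Gamma(v)|\le3d_v$.
\item For $i\ne k$, at least $\alpha^2d_i/4$ vertices $a\in N_G(i)\setminus N_H(k)$ form a test pair with $i$.
\item $\sum_s\big(|N_G(v)\cap T_s|-2m_{v,s}\big)_+\lesssim\log n$, and $|N_\Gamma(v)\cap U_s|\lesssim m_{v,s}+\log n$.
\item $\sum_r2^{-r}\sum_{a'\in U_s}\tQ^{\Gamma,s,r}_{aa'}\lesssim d_a$.
\item If $\Gamma\in\{G,H\}$, then $\sum_r2^{-r}\sum_{a'\in U_s}\big(Q^{\Gamma,s,r}_{aa'}\wedge\eta2^r-\tQ^{\Gamma,s,r}_{aa'}\wedge\eta2^r\big)^2\lesssim\eta d_a$.
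\end{enumerate}
\end{lemma}

By (a), $T_s\subset W_s\subset U_s$, and $d_b\in[d_a/2,2d_a]$ whenever $(a,b)\in\cM_0$.

\begin{proof}
Parts (a), (b) and the second half of (c) are Chernoff bounds; the mean in (b) is at least $\alpha^2(d_i-1)/2$. The summands in the first half of (c) are independent, and each has exponential moment at most $1+e^{(e-3)m_{v,s}}\le2$. Markov's inequality gives the claim.

Let $S_j=\sum_aw_a\Gamma_{ja}$ for fixed $w_a\in[0,1]$. We claim that with probability $1-O(n^{-12})$,
\begin{equation}\label{eq:chi}
\sum_{j\in N_\Gamma(v)}\big(\sqrt{S_j}-\sqrt{\E S_j}\big)^2\lesssim d_v\qquad\text{for all }v .
\end{equation}
Deleting the term $a=v$ changes $\sqrt{S_j}-\sqrt{\E S_j}$ by at most $2$ and makes the sums independent of $N_\Gamma(v)$. Each pair of vertices enters at most two of the sums. So \eqref{eq:chi} follows from (a), \eqref{eq:sqrt} and Corollary~\ref{cor:finner}. We use it with $w_a=1$, with $w_a=\one\{a\in U_s\}$, and with $w_a=\psi(2^{-s}d_a)^2$.

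Put $n_j=|N_\Gamma(j)\cap U_s|$. Since $\sum_r2^{-r}\psi(2^{-r}m)^2\lesssim1/m$, the sum in (d) is $\lesssim\sum_{j\in N_\Gamma(a)}n_j/m_{j,s}$. Also $n_j\le4m_{j,s}+2(\sqrt{n_j}-\sqrt{\E n_j})^2$. Thus (d) follows from (a) and \eqref{eq:chi}.

For (e), take $\Gamma=G$ and write $M_j=M^G_{j,s}$ and $m_j=m_{j,s}$. We have $(x\wedge\tau-x'\wedge\tau)^2\le4\tau(\sqrt x-\sqrt{x'})^2$. The square roots of $Q^{G,s,r}_{aa'}$ and $\tQ^{G,s,r}_{aa'}$ are Euclidean norms of vectors indexed by $j$. By the triangle inequality, the sum in (e) is therefore at most
\begin{equation}\label{eq:e1}
4\eta\sum_{j\in N_G(a)}n_j\sum_r\big(\psi(2^{-r}M_j)-\psi(2^{-r}m_j)\big)^2 .
\end{equation}
The inner sum has at most $14$ nonzero terms. It is $\lesssim(\sqrt{M_j}-\sqrt{m_j})^2/(M_j\vee m_j)$: use the Lipschitz property of $\psi$ if $M_j/m_j\in[1/4,4]$, and $0\le\psi\le1$ otherwise. Moreover $n_j\le M_j$ by (a). The inner sum vanishes unless $M_j\wedge m_j<2^{s+7}$, and in that case $X_j,d_j\lesssim2^s$. For such $j$, with $S_j=\sum_vG_{jv}\psi(2^{-s}d_v)^2$, the triangle inequality gives
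\begin{align*}
(\sqrt{M_j}-\sqrt{m_j})^2
&\lesssim2^{-s}(X_j-d_j)^2+\sum_{v\in N_G(j)}\big(\psi(2^{-s}X_v)-\psi(2^{-s}d_v)\big)^2+(\sqrt{S_j}-\sqrt{\E S_j})^2\\
&\lesssim(\sqrt{X_j}-\sqrt{d_j})^2+1+(\sqrt{S_j}-\sqrt{\E S_j})^2 .
\end{align*}
For the middle term we used \eqref{eq:chi} and the fact that $x\mapsto\psi(x^2)$ is Lipschitz. Summing over $j\in N_G(a)$ with \eqref{eq:chi} shows that \eqref{eq:e1} is $\lesssim\eta d_a$.
\end{proof}

\section{Fake Pairs}

This section proves Lemma~\ref{lem:fake}. Sections~\ref{sec:system} and~\ref{sec:key} show that a pseudo-matching which respects degrees cannot fit random codegrees to a fixed target. Section~\ref{sec:dense} applies this to the distance $D$, and Sections~\ref{sec:sparse} and~\ref{sec:finish} apply it to $\cK$.

\subsection{Conditioning}\label{sec:system}

In both applications we choose disjoint vertex sets $A,B,J$. We condition on all types, and on $(G_e,H_e)$ for every pair $e$ that does not join $A$ to $J$. The edges of $H$ at $B$ are then known, while the test and spare pairs between $A$ and $J$ are still independent fair coins in $G$. The next definition describes what remains.

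\begin{definition}[System]
A \emph{system} consists of disjoint sets $A,B,J\subset[n]$ and the following data.
\begin{itemize}[itemsep=0pt]
\item Entries $G_{ja}\in\{0,1\}$ for $j\in[n]$ and $a\in A$. Some pairs $ja$ with $j\in J$ are labelled test or spare, and their entries are independent fair coins. All other entries are deterministic. We put $X_a=\sum_jG_{ja}$.
\item Nonnegative integers $Y_b$ for $b\in B$.
\item A finite set of \emph{layers} $r$. Each has weights $\chi^r_j\in[0,1]$ for $j\in[n]$, a set $J_r\subset J$ on which $\chi^r=1$, targets $q^r_{bb'}=q^r_{b'b}\ge0$ for distinct $b,b'\in B$, and a bounded function $\rho_r:\mathbb Z_{\ge0}\to[0,\infty)$. The sets $J_r$ are disjoint.
\end{itemize}
For distinct $a,a'\in A$ define
\begin{gather*}
Q^r_{aa'}=\sum_j\chi^r_jG_{ja}G_{ja'},\qquad \mu^r_{aa'}=\E Q^r_{aa'},\qquad \ell^r_{aa'}=\big\lfloor(\mu^r_{aa'})^{1/2}\big\rfloor,\qquad \rho^r_{aa'}=\rho_r(\ell^r_{aa'}),\\
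\theta_{aa'}=\sum_r\rho^r_{aa'}\,\#\{j\in J_r: ja\text{ and }ja'\text{ are test pairs}\}.
\end{gather*}
\end{definition}

Within a system, sums over $a,a'$ or $b,b'$ run over distinct vertices, and $\theta_{aa}=0$. We drop the indices $r,a,a'$ from $Q,\mu,\ell,\rho$ when they are clear.

\begin{definition}[Regularity]
A system is \emph{$(V,t,\Lambda,\xi)$-regular} if the following hold.
\begin{enumerate}[label=(S\arabic*),itemsep=1pt]
\item The number $t\ge1/\xi$ is an integer, and $|A|$, $|B|$ and the number of layers are at most $e^t$.
\item For all $a,a'\in A$ and $b\in B$,
\[
\sum_{r,a''}\rho^r_{aa''}\mu^r_{aa''}\le V,\qquad
t\sum_r\rho^r_{aa'}\mu^r_{aa'}\le\xi^2V,\qquad
\sum_{r,b'}q^r_{bb'}\sup_{\ell\ge(q^r_{bb'})^{1/2}-3\Lambda}\rho_r(\ell)\le V .
\]
\item For $j\in J_r$ let $\beta_j=\sup_\ell\rho_r(\ell)^{1/2}$. There is a set $A_j\subset A$, containing every $a$ for which $ja$ is a test pair, with $|A_j|\beta_j\le\sqrt V$. Also $t\beta_j\le\xi\sqrt V$. At most $e^t$ distinct sets occur among the $A_j$.
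\item For some $d_*\ge\xi^{-2}$, each $a\in A$ surely has $X_a\le d_*$ and lies in at least $\alpha^3d_*/100$ spare pairs.
\end{enumerate}
\end{definition}

A codegree may be far larger than its fluctuations, so we view it through a window around its mean. For $\Lambda\ge2$ and an integer $\ell\ge0$, let $u_\ell=(\ell-\Lambda)_+^2$, $v_\ell=(\ell+\Lambda)^2$, and
\[
F_\ell(x)=\big(\min\{x-u_\ell,\ 2v_\ell-u_\ell-x\}\big)_+\qquad(x\ge0).
\]
This function is $1$-Lipschitz and equals $x-u_\ell$ on $[u_\ell,v_\ell]$. Since $2v_\ell-u_\ell\le(\ell+3\Lambda)^2$,
\begin{equation}\label{eq:F}
F_\ell(x)=0\ \text{ unless }\ \ell-\Lambda<\sqrt x<\ell+3\Lambda,\qquad\text{and}\qquad F_\ell(x)\le8\Lambda\sqrt x .
\end{equation}
The \emph{error} of a pseudo-matching $Z$ on a subset of $A\times B$ is
\[
\cE(Z)=\sum_{r,a,a',b,b'}\rho^r_{aa'}\Big(F_{\ell^r_{aa'}}(q^r_{bb'})-F_{\ell^r_{aa'}}(Q^r_{aa'})\Big)^2Z_{ab,a'b'} .
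\]

\begin{proposition}\label{prop:key}
For every $\gamma\in(0,1)$ there are $\Lambda\ge2$ and $\xi,\lambda\in(0,1)$, depending only on $\gamma$ and $\alpha$, with the following property. For every $(V,t,\Lambda,\xi)$-regular system there are random variables $h_a\ge0$ $(a\in A)$, on an extension of its probability space, such that
\begin{equation}\label{eq:h}
\E\exp\Big(\lambda\sum_{a\in A'}h_a\Big)\le\exp(\lambda\gamma|A'|)\qquad\text{for every }A'\subset A,
\end{equation}
and such that, with probability at least $1-e^{-t}$, every pseudo-matching $Z$ on $\{(a,b)\in A\times B:|\sqrt{X_a}-\sqrt{Y_b}|\le\xi\}$ satisfies
\begin{equation}\label{eq:key}
\sum_{a,a'}\theta_{aa'}y_{aa'}\lesssim\gamma V\tr Z+\gamma^{-1}\cE(Z)+V\sum_ah_az_a .
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:key}}\label{sec:key}

We choose $\Lambda$ large, then an integer $K$ large, and then $\xi$ small. Let $\sigma_{ja}=2G_{ja}-1$ for test pairs and $\sigma_{ja}=0$ for all other pairs. Put
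\[
S^r_{aa'}=\sum_{j\in J_r}\sigma_{ja}\sigma_{ja'},\qquad
\mathcal T(Z)=\sum_{r,a,a',b,b'}\rho^r_{aa'}S^r_{aa'}F_{\ell^r_{aa'}}(q^r_{bb'})Z_{ab,a'b'} .
\]
We show that $\mathcal T(Z)$ is always small, whereas a small error would force it to be close to $\frac14\sum\theta_{aa'}y_{aa'}$.

\medskip\noindent\textbf{Step 1: norm bounds.}
Let $\beta_{jaa'}=(\rho^r_{aa'})^{1/2}$ if $j\in J_r$, $a\neq a'$ and $ja,ja'$ are test pairs, and let $\beta_{jaa'}=0$ otherwise. Each such $j$ contributes $1/4$ to $\mu^r_{aa'}$, so
\begin{equation}\label{eq:theta}
\theta_{aa'}=\sum_j\beta_{jaa'}^2\le4\xi^2V/t,\qquad \sum_{a'}\theta_{aa'}\le4V .
\end{equation}
Consider a block matrix $\mathbf B=\big(\sum_j\sigma_{ja}\sigma_{ja'}B_{jaa'}\big)_{a,a'}$ of dimension at most $e^{2t}$, with deterministic coefficients satisfying $\|B_{jaa'}\|\le\beta_{jaa'}$. By \eqref{eq:theta}, (S3), Lemma~\ref{lem:norm} and Markov's inequality,
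\begin{equation}\label{eq:B}
\|\mathbf B\|\lesssim\sqrt V\quad\text{in $L^{2t}$, and with probability at least }1-e^{-10t}.
\end{equation}
Take $B_{jaa'}=\beta_{jaa'}e_1e_r^{\top}$ for $j\in J_r$, where the layers index a standard basis. The rows of this matrix show that, with the same probability,
\begin{equation}\label{eq:rows}
\sum_{r,a'}\rho^r_{aa'}(S^r_{aa'})^2\lesssim V\qquad\text{for all }a\in A .
\end{equation}

\medskip\noindent\textbf{Step 2: colors.}
Let $w=\lceil3\xi\sqrt{d_*}\rceil\le4\xi\sqrt{d_*}$. Every allowed pair $(a,b)$ has $|X_a-Y_b|\le w$. Given the signs $\sigma$, the $X_a$ are independent, and each is a constant plus a $\mathrm{Bin}(f_a,1/2)$ variable with $f_a\ge\alpha^3d_*/100$. By unimodality, the total variation distance between this law and its shift by one is its largest atom, which is at most $f_a^{-1/2}$. Averaging over $Kw$ shifts shows that $X_a\bmod Kw$ is within distance $O(K\xi\alpha^{-3/2})$ of uniform.

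Given $\sigma$, couple each $X_a\bmod Kw$ optimally, and independently for different $a$, with a uniform variable $X'_a\in\{0,\dots,Kw-1\}$. Say that $a$ \emph{fails} if the two differ. The \emph{colors} $g(a)=\lfloor X'_a/w\rfloor\in\mathbb Z/K\mathbb Z$ are independent, uniform, and independent of $\sigma$. Let $B_g$ be the set of $b\in B$ for which $\lfloor Y_b/w\rfloor$ is congruent to $g-1$, $g$ or $g+1$ modulo $K$. Each $b$ lies in three of these sets. If $a$ does not fail and $(a,b)$ is allowed, then $b\in B_{g(a)}$.

Deleting from $Z$ all pairs $(a,b)$ with $a$ failing lowers the left side of \eqref{eq:key} by at most $8V\sum_{a\text{ fails}}z_a$, by \eqref{eq:theta}. It does not increase the right side. We will take $h_a\ge\one\{a\text{ fails}\}$, so we may assume that $Z$ is supported on pairs with $b\in B_{g(a)}$.

\medskip\noindent\textbf{Step 3: upper bound on $\mathcal T(Z)$.}
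At most $e^{3t}$ pairs $(r,\ell)$ occur as $(r,\ell^r_{aa'})$. For each of them, and for colors $g,g'$, define matrices
\begin{align*}
S^{r\ell gg'}&=\big(\rho_r(\ell)^{1/2}S^r_{aa'}\one\{\ell^r_{aa'}=\ell\}\big)_{g(a)=g,\ g(a')=g'},\\
R^{r\ell gg'}&=\big(\rho_r(\ell)^{1/2}F_\ell(q^r_{bb'})\big)_{b\in B_g,\ b'\in B_{g'}},
\end{align*}
with entries $0$ when $a=a'$ or $b=b'$. Then $\mathcal T(Z)=\sum_{r,\ell,g,g'}\sum S^{r\ell gg'}_{aa'}R^{r\ell gg'}_{bb'}Z_{ab,a'b'}$. By \eqref{eq:F} and (S2),
\begin{equation}\label{eq:Rrows}
\sum_{r,\ell,g'}\sum_{b'}(R^{r\ell gg'}_{bb'})^2\lesssim\Lambda^3V\qquad\text{for all $g$ and }b\in B_g .
\end{equation}

By Chernoff bounds, with probability at least $1-e^{-5t}$ the colors satisfy, for all $a,j,g$,
\[
\sum_{a':\,g(a')=g}\theta_{aa'}\lesssim V/K+\xi^2V,\qquad \#\{a\in A_j:g(a)=g\}\lesssim|A_j|/K+t .
\]
Fix such colors and apply Lemma~\ref{lem:norm} on the vertices of colors $g$ and $g'$. After a union bound, with probability at least $1-e^{-5t}$,
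\begin{equation}\label{eq:Ssmall}
\|S^{r\ell gg'}\|\lesssim(K^{-1/2}+\xi)\sqrt V\qquad\text{for all }r,\ell,g,g'.
\end{equation}

Split the singular value decomposition of each $R^{r\ell gg'}$ into a \emph{low} part, with singular values at most $\gamma\sqrt V$, and a \emph{high} part. The low parts together contribute $\langle\mathbf B,Z\rangle$ to $\mathcal T(Z)$, where the coefficient $B_{jaa'}$, for $j\in J_r$, is $\beta_{jaa'}$ times the low part of $R^{r,\ell^r_{aa'},g(a),g(a')}$. These coefficients are independent of $\sigma$. By \eqref{eq:B} we have $\|\mathbf B\|\lesssim\gamma V$, so the contribution is $\lesssim\gamma V\tr Z$.

For the high parts, write $Z$ as the Gram matrix of vectors $x_{ab}$. Fix $r,\ell,g,g'$, drop them from the notation, and let $\sum_l\tau_lf_lf_l'^{\top}$ be the high part of $R$. By \eqref{eq:orth} we have $\|\sum_bf(b)x_{ab}\|^2=\sum_bf(b)^2Z_{ab}$. So the contribution of this part is
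\begin{multline*}
\sum_l\tau_l\sum_{a,a'}S_{aa'}\Big\langle\sum_bf_l(b)x_{ab},\sum_{b'}f'_l(b')x_{a'b'}\Big\rangle\\
\le\frac{\|S\|}2\sum_l\tau_l\Big(\sum_{g(a)=g}\sum_bf_l(b)^2Z_{ab}+\sum_{g(a')=g'}\sum_{b'}f'_l(b')^2Z_{a'b'}\Big).
\end{multline*}
Since $\tau_l>\gamma\sqrt V$, we have $\sum_l\tau_lf_l(b)^2\le(\gamma\sqrt V)^{-1}\sum_{b'}R_{bb'}^2$, and likewise for $f'_l$. By \eqref{eq:Rrows} and \eqref{eq:Ssmall}, the high parts contribute $\lesssim(K^{-1/2}+\xi)\Lambda^3\gamma^{-1}V\tr Z$ in total. Our choice of $K$ and $\xi$ now gives
\begin{equation}\label{eq:upper}
\mathcal T(Z)\lesssim\gamma V\tr Z .
\end{equation}

\medskip\noindent\textbf{Step 4: the signal.}
Let $\Phi_{aa'}=\sum_r\rho\,S^r_{aa'}(Q-u_\ell)$, with zero diagonal. We claim that with probability at least $1-e^{-5t}$,
\begin{equation}\label{eq:signal}
\|\Phi-\theta/4\|\lesssim\Lambda\sqrt\xi\,V\le\gamma V .
\end{equation}
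Write $Q-u_\ell=(\mu-u_\ell)+\sum_{j'\in J}\chi^r_{j'}(G_{j'a}G_{j'a'}-\E G_{j'a}G_{j'a'})$ and multiply by $S^r_{aa'}=\sum_{j\in J_r}\sigma_{ja}\sigma_{ja'}$. There are three kinds of terms.

\emph{Terms containing $\mu-u_\ell$.} We have $0\le\sqrt\rho\,(\mu-u_\ell)\le2(\Lambda+1)\sqrt{\rho\mu}\lesssim\Lambda\xi\sqrt V$. By \eqref{eq:B}, these terms form a matrix of norm $\lesssim\Lambda\xi V$.

\emph{Terms with $j'\ne j$.} Their sum is four times the average, over uniform subsets $J'\subset J$, of the sum restricted to $j\in J'$ and $j'\notin J'$. Fix $J'$. The factors
\[
\sqrt{\rho^r_{aa'}}\sum_{j'\notin J'}\chi^r_{j'}(G_{j'a}G_{j'a'}-\E G_{j'a}G_{j'a'})
\]
are independent of the signs $\sigma_{ja}$ with $j\in J'$. Each $j'$ for which $G_{j'a}G_{j'a'}$ is random contributes at least $\chi^r_{j'}/4$ to $\mu$. By Hoeffding's inequality, the factors are therefore subgaussian with variance proxy $\rho\mu\le\xi^2V/t$. There are at most $e^{3t}$ of them, so their maximum modulus is $\lesssim\xi\sqrt V$ in $L^{2t}$. Apply \eqref{eq:B} conditionally on the factors, and then average over $J'$. The resulting matrix has norm $\lesssim\xi V$ in $L^{2t}$, and Markov's inequality applies.

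\emph{Terms with $j'=j$.} For two test pairs,
\[
\sigma_{ja}\sigma_{ja'}(G_{ja}G_{ja'}-1/4)=(1+\sigma_{ja}+\sigma_{ja'})/4 .
\]
So these terms sum to $(\theta+\Psi+\Psi^{\top})/4$, where $\Psi=\sum_{j,a}\sigma_{ja}e_a\omega_{ja}^{\top}$ and $\omega_{ja}=(\beta_{jaa'}^2)_{a'}$. By (S3), $\|\omega_{ja}\|_1\le|A_j|\beta_j^2\le\xi V/t$. Hence, by \eqref{eq:theta}, both $\sum\|\omega_{ja}\|_2^2e_ae_a^{\top}$ and $\sum\omega_{ja}\omega_{ja}^{\top}$ have row sums at most $4\xi V^2/t$. Theorem~\ref{thm:tropp} gives $\|\Psi\|\lesssim\sqrt\xi\,V$ with probability at least $1-e^{-10t}$. This proves \eqref{eq:signal}.

\medskip\noindent\textbf{Step 5: conclusion.}
Let $o_a=\sum_{r,a'}\rho\,\big(F_\ell(Q)-(Q-u_\ell)\big)^2$, which measures the codegrees at $a$ that fall outside their windows. By Cauchy--Schwarz, \eqref{eq:rows} and \eqref{eq:pm},
\[
\big|\mathcal T(Z)-\langle\Phi,y\rangle\big|\lesssim(V\tr Z)^{1/2}\Big(\cE(Z)+\sum_ao_az_a\Big)^{1/2}\le\gamma V\tr Z+\gamma^{-1}\Big(\cE(Z)+\sum_ao_az_a\Big).
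\]
Since $y$ is positive semidefinite with trace $\tr Z$, \eqref{eq:signal} gives $|\langle\Phi-\theta/4,y\rangle|\lesssim\gamma V\tr Z$. Together with \eqref{eq:upper}, this proves \eqref{eq:key} with
\[
h_a=\one\{a\text{ fails}\}+\frac{o_a}{\gamma V}.
\]
The events used do not depend on $Z$, and their failure probabilities add up to less than $e^{-t}$.

It remains to check \eqref{eq:h}. Terms with $\mu=0$ contribute nothing to $o_a$. For the others let $x=(Q-\mu)/\sqrt\mu$. Hoeffding's inequality, as in Step 4, gives $\PP[|x|\ge u]\le2e^{-u^2/2}$. If $Q\notin[u_\ell,v_\ell]$, then $|x|\ge\Lambda-1$. Also $|F_\ell(Q)-(Q-u_\ell)|\le2|Q-\mu|$, because $\mu\in[u_\ell,v_\ell]$. Thus
\[
o_a\le16\sum_{r,a'}\rho\mu\,U^r_{aa'},\qquad U^r_{aa'}=\tfrac14x^2\one\{|x|\ge\Lambda-1\},\qquad \E e^{U^r_{aa'}}\le1+O(1/\Lambda).
\]
Give $U^r_{aa'}$ the weight $\rho\mu$. By (S2), each coin affects terms of total weight at most $2V$. Corollary~\ref{cor:finner} yields
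\[
\E\exp\Big(\sum_{a\in A'}\frac{o_a}{32V}\Big)\le\exp\big(O(|A'|/\Lambda)\big).
\]
The failures are independent given $\sigma$, so $\E\exp\big(\sum_{a\in A'}\one\{a\text{ fails}\}\big)\le\exp\big(O(K\xi\alpha^{-3/2}|A'|)\big)$. Cauchy--Schwarz now gives \eqref{eq:h} with $\lambda=\gamma/64$. \qed

\subsection{Dense Scales}\label{sec:dense}

\begin{definition}
A pair of distinct vertices $a,a'$ is \emph{$(i,s)$-heavy} if $Q^{\hG}_{aa'}\ge\eta m_{i,s}/8$. A scale $s$ that is upward for $i$ is \emph{dense for $i$} if $N_G(i)\cap T_s$ contains at least $\varepsilon^2m_{i,s}^2$ ordered $(i,s)$-heavy pairs. Otherwise it is \emph{sparse for $i$}.
\end{definition}

\begin{lemma}\label{lem:dense}
With high probability, every fake pair $(i,k)\in\cM$ satisfies $\sum_{s\text{ dense for }i}m_{i,s}\lesssim\varepsilon d_i$.
\end{lemma}

\begin{proof}
Fix $i\ne k$. By Lemma~\ref{lem:typical}(a) we may assume $d_k\le2d_i$. The scales with $\sum_{b\in U_s}p_{kb}>m_{i,s}/\varepsilon$ satisfy $\sum m_{i,s}\le5\varepsilon d_k\le10\varepsilon d_i$, and we ignore them. Fix any other upward scale $s$, write $m=m_{i,s}\in[L,2^{s+3}]$, and put
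\[
A=(N_G(i)\cap T_s)\setminus(N_H(k)\cup\{k\}),\qquad B=N_H(k)\cap U_s,\qquad J=[n]\setminus(A\cup B\cup\{i,k\}).
\]
In this proof $c,c',c''$ are positive constants depending only on $\alpha,\varepsilon,\eta$. We first show that the following hold with probability $1-O(m^2e^{-cm})$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $|N_G(i)\cap T_s|\le2m$ and $|B|\le2m/\varepsilon$.
\item Each $a\in A$ has $|N_{\hG}(a)|\le6\cdot2^s$ and forms a spare pair with at least $\alpha^32^s/2$ vertices of $J$.
\item If $a\ne a'\in A$ and $Q^{\hG}_{aa'}\ge\eta m/16$, then at least $\alpha^4Q^{\hG}_{aa'}/16$ vertices of $J$ form test pairs with both $a$ and $a'$.
\item If $s$ is dense for $i$, then $A$ contains at least $\alpha^2\varepsilon^2m^2/4$ ordered pairs $a\neq a'$ with $Q^{\hG}_{aa'}\ge\eta m/16$.
\end{enumerate}

Item (i) is a Chernoff bound. For (ii) and (iii), note that a vertex $j\notin\{i,k\}$ lies in $J$ whenever $G_{ij}=H_{kj}=0$. These events are independent and have probability at least $\alpha^2$. Given $G_{ia}=1$, the bounds in (ii) thus fail for $a\in T_s\setminus\{i,k\}$ with probability $O(e^{-cm})$. We sum this over $a$ with weights $p_{ia}$, whose total is at most $m$. For (iii), condition on $G_{ia}=G_{ia'}=1$ and on the edges of $\hG$ at $a$ and $a'$. Independently, each common neighbor $j\notin\{i,k\}$ forms two test pairs and has $G_{ij}=H_{kj}=0$ with probability at least $\alpha^4/4$. Apply a Chernoff bound and sum over $a,a'$ with weights $p_{ia}p_{ia'}$.

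For (iv), condition on all pairs not containing $k$. Count the ordered pairs in $(N_G(i)\cap T_s)\setminus\{k\}$ that have at least $\eta m/16$ common $\hG$-neighbors other than $k$. If $s$ is dense and (i) holds, this set has at most $2m$ vertices and the count is at least $\varepsilon^2m^2-4m\ge\varepsilon^2m^2/2$. Each vertex of the set belongs to $A$ independently with probability at least $\alpha$, and lies in at most $4m$ ordered pairs. McDiarmid's inequality gives (iv).

The sets $A,B,J$ are determined by pairs containing $i$ or $k$, none of which joins $A$ to $J$. So we may condition as in Section~\ref{sec:system}. This determines whether (i)--(iv) hold and whether $s$ is dense; assume that all of this is the case. Consider the system with one layer, $\chi\equiv1$, $J_1=J$, $q=Q^H$, and
\[
\rho(\ell)=\ell^{-2}\one\{\ell^2\ge\kappa m\},\qquad\kappa=2^{-12}\alpha^4\eta .
\]
Choose $\gamma$ small in terms of $\alpha,\varepsilon,\eta$, and let $\Lambda,\xi,\lambda$ be given by Proposition~\ref{prop:key}. We may assume $\zeta\le\xi$. Take
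\[
V=\frac{8m}{\kappa\varepsilon},\qquad t=\lfloor\xi^2m\rfloor,\qquad A_j=A,\qquad d_*=6\cdot2^s .
\]
Since $m\ge L$ is large, $\rho(\ell)\ne0$ implies $\ell\ge3\Lambda$. Hence every summand in (S2) is at most $4$. Also $\beta_j\le(\kappa m)^{-1/2}$. With (i) and (ii), this shows that the system is $(V,t,\Lambda,\xi)$-regular.

For a pair counted in (iv), item (iii) gives $\mu\ge2^{-10}\alpha^4\eta m$. Thus $\kappa m\le\ell^2\le Q^{\hG}_{aa'}$, and so $\theta_{aa'}\ge\alpha^4/16$. Let $Z$ be a pseudo-matching on $\cM_0\cap(A\times B)$ and put $\Delta=\Delta(Z,A)$. Then
\[
\sum_{a,a'}\theta_{aa'}y_{aa'}\ge\frac{\alpha^4}{16}\Big(\frac{\alpha^2\varepsilon^2m^2}4-\Delta\Big).
\]
For $\ell\ge3\Lambda$, \eqref{eq:F} shows that $x\mapsto F_\ell(x^2)/\ell$ is $4$-Lipschitz and bounded by $16\Lambda$. The entries of $Z$ at inconsistent pairs have total mass at most $\Delta$. Hence $\cE(Z)\lesssim\zeta^2m^2+\Lambda^2\Delta$. By \eqref{eq:h}, $\sum_ah_a\le3\gamma m$ with probability at least $1-e^{-\lambda\gamma m}$. Then \eqref{eq:key} reads
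\[
\alpha^4\Big(\frac{\alpha^2\varepsilon^2m^2}4-\Delta\Big)\lesssim\frac{\gamma m^2}{\kappa\varepsilon}+\frac{\zeta^2m^2+\Lambda^2\Delta}{\gamma}.
\]
By the choice of $\gamma$, and then of $\zeta$, this forces $\sqrt\Delta\ge c'm$.

Let $E_s$ be the event that $s$ is dense for $i$ and some pseudo-matching on $\cM_0\cap(A\times B)$ has $\sqrt{\Delta(Z,A)}<c'm_{i,s}$. We have shown that $\PP(E_s)\le e^{-c''m_{i,s}}$, and so $\E\exp(c''m_{i,s}\one_{E_s})\le2$. The event $E_s$ depends only on the types and entries of pairs that meet $U_s$. Each pair meets at most ten of these sets. By Corollary~\ref{cor:finner}, with probability $1-O(n^{-12})$,
\[
\sum_sm_{i,s}\one_{E_s}\lesssim(\log n)/c''\le\varepsilon d_i .
\]
Take a union bound over $i,k$.

Finally, by Lemma~\ref{lem:typical}(a), a pseudo-matching in the definition of $\Delta_s(i,k)$, restricted to the pairs $(a,b)$ with $a\in A$, lives on $\cM_0\cap(A\times B)$. So each dense scale that was not ignored, and for which $E_s$ does not occur, has $\sqrt{\Delta_s(i,k)}\ge c'm_{i,s}$. If $(i,k)\in\cM$, these scales satisfy $\sum m_{i,s}\le(\zeta X_i+1)/c'\le\varepsilon d_i$.
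\end{proof}

\subsection{Sparse Scales}\label{sec:sparse}

From now on, $\Lambda,\xi,\lambda$ are the constants of Proposition~\ref{prop:key} for $\gamma=\varepsilon$. We may assume $\zeta\le\xi$. Let $(P_1,P_2,P_3)$ be a partition of $[n]$. Condition on all types, and on $(G_e,H_e)$ for the pairs that do not join $P_1$ to $P_3$. For each scale $s$ with $T_s\ne\emptyset$, define a system as follows. Its sets are
\[
A=P_1\cap T_s,\qquad B=P_2\cap U_s,\qquad J=P_3 .
\]
Its layers are the integers $r$ with $\frac12(L\vee2^{-s}d^2)\le2^r\le2^{s+3}$, and
\begin{gather*}
\chi^r_j=\psi(2^{-r}m_{j,s})^2,\qquad q^r=\tQ^{H,s,r},\qquad \rho_r(\ell)=2^{-r}\one\{\ell^2\le\eta2^r/4\},\\
J_r=\{j\in P_3:s\text{ is upward for }j,\ 2^r\le m_{j,s}<2^{r+1}\}.
\end{gather*}
Thus $Q^r=\tQ^{G,s,r}$. By \eqref{eq:upward}, every $j\in P_3$ for which $s$ is upward lies in some $J_r$. Set $V=C2^s$ for a large absolute constant $C$.

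\begin{definition}
Given $G$, $H$ and the types, a partition is \emph{good} if there are numbers $h_a\ge0$ $(a\in P_1)$ such that
\begin{equation}\label{eq:hsum}
\sum_{a\in N_G(v)\cap P_1}h_a\le4\varepsilon d_v\qquad\text{for all }v\in[n],
\end{equation}
and such that, for every $s$, \eqref{eq:key} holds with $\gamma=\varepsilon$ for all pseudo-matchings on $\cM_0\cap(A\times B)$.
\end{definition}

\begin{lemma}\label{lem:good}
With high probability, at least $99\%$ of the $3^n$ partitions are good.
\end{lemma}

\begin{proof}
By Markov's inequality, it suffices to show that an independent uniform partition is good with high probability. Take $t=\lceil20\log n\rceil$, $A_j=N_{\hG}(j)\cap A$ and $d_*=6\cdot2^s$. Regularity is determined by the conditioning. We check that it holds for all $s$ with high probability.

Condition (S1) is clear. The first and third bounds in (S2) follow from Lemma~\ref{lem:typical}(d) for $\hG$ and for $H$. For the second, $\rho\mu\le1$ in each layer, and the number of layers is $\lesssim1+\log(2^{s+1}/d)\lesssim2^s/d$. So $t\sum_r\rho\mu\lesssim2^s/c_1$. For (S3), every $j\in J_r$ has $\beta_j\lesssim m_{j,s}^{-1/2}\le2^{s/2}/d$, so $t\beta_j\lesssim2^{s/2}/c_1$. By Lemma~\ref{lem:typical}(c) and \eqref{eq:upward},
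\[
|A_j|\beta_j\lesssim(m_{j,s}+\log n)\,m_{j,s}^{-1/2}\lesssim2^{s/2}.
\]
Condition (S4) follows from Lemma~\ref{lem:typical}(a) and a Chernoff bound, since the expected number of spare pairs from $a$ to $P_3$ is at least $\alpha d_a/3$.

Now apply Proposition~\ref{prop:key} to each system. Different systems use disjoint sets of coins, so we may take their variables $h_a$ to be conditionally independent. Then \eqref{eq:h} holds for all subsets of $P_1$ that are determined by the conditioning. Apply it to $N_{\hG}(v)\cap P_1$, which has at most $3d_v$ elements. Since $\lambda\varepsilon d\ge12\log n$, this gives \eqref{eq:hsum}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:fake}}\label{sec:finish}

Assume the conclusions of Lemmas~\ref{lem:typical}, \ref{lem:dense} and~\ref{lem:good}. The rest of the argument is deterministic. The second assertion of Lemma~\ref{lem:fake} follows from Lemma~\ref{lem:typical}(a),(b). Let $Z\in\cK$. In this subsection, $z$ and $y$ are the marginals of the restriction of $Z$ to fake pairs. We show that
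\[
\cW:=\sum_ad_az_a=O(n^{-2}).
\]

\medskip\noindent\textbf{Fake pairs have many fake neighbors.}
Let $(i,k)\in\cM$ be fake. In \eqref{eq:edge} for $(i,k)$, each $a\in N_G(i)$ contributes at most $Z_{ik}$. So the vertices $a$ of Lemma~\ref{lem:typical}(b) contribute at least $(\alpha^2d_i/4-\alpha^2X_i/10)Z_{ik}-n^{-5}$. They contribute only through fake pairs $(a,b)$, because $b\in N_H(k)$ and $a\notin N_H(k)$. Summing over $k$ gives
\begin{equation}\label{eq:closed}
\sum_{a\in N_G(i):\ ia\text{ a test pair}}y_{ia}\ge\frac{\alpha^2}8d_iz_i-n^{-4}.
\end{equation}

Call $(i,a)$ \emph{useful} if $a\in N_G(i)$, $ia$ is a test pair, and $a\in T_s$ for a scale $s$ that is sparse for $i$. Sum \eqref{eq:closed} over $i$. By symmetry of $y$, at least half of the total comes from terms with $d_a\ge d_i$, and for these the scale of $a$ is upward for $i$. If $z_i>0$, then Lemmas~\ref{lem:dense} and~\ref{lem:typical}(c) show that $i$ has $\lesssim\varepsilon d_i$ neighbors at dense scales. Each contributes at most $z_i$. Also, the entries $Z_{ik,ab}$ with $k\neq i$ and $b=i$ add up to at most $\sum_iz_i\le\varepsilon\cW$. Hence
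\[
\sum_{(i,a)\text{ useful}}\ \sum_{k\ne i}\ \sum_{b\notin\{a,i\}}Z_{ik,ab}\ge\frac{\alpha^2}{20}\cW-n^{-3}.
\]
For distinct $i,a,b$, a uniform partition is good and has $a\in P_1$, $b\in P_2$, $i\in P_3$ with probability at least $1/27-1/100>1/40$. So we can fix a good partition for which
\begin{equation}\label{eq:survive}
\sum_{\substack{(i,a)\text{ useful}\\ i\in P_3,\ a\in P_1}}\langle x_i,x'_a\rangle\ge\frac{\alpha^2}{800}\cW-n^{-3}.
\end{equation}
Here $Z$ is the Gram matrix of vectors $x_{ab}$, and $x_i=\sum_{k\ne i}x_{ik}$, $x'_a=\sum_{b\in P_2}x_{ab}$. By \eqref{eq:orth}, $\|x_i\|^2=z_i$ and $\|x'_a\|^2\le z_a$.

Let $Z^s$ be the restriction of $Z$ to $(P_1\cap T_s)\times(P_2\cap U_s)$, and let $\theta^s$ belong to the system at scale $s$. If $a\in T_s$ and $(a,b)\in\cM$, then $b\in U_s$. So the marginals of $Z^s$ are $\langle x'_a,x'_{a'}\rangle$. We bound the quantity
\[
\Theta=\sum_s\sum_{a,a'\in P_1\cap T_s}\theta^s_{aa'}\langle x'_a,x'_{a'}\rangle
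\]
from both sides.

\medskip\noindent\textbf{Lower bound.}
Fix $i\in P_3$ and a scale $s$ that is sparse for $i$. Put $m=m_{i,s}$, let $r$ be the layer with $i\in J_r$, and let $A_{i,s}=\{a\in P_1\cap T_s:(i,a)\text{ is useful}\}$. If $a\ne a'\in A_{i,s}$ are not $(i,s)$-heavy, then
\[
(\ell^r_{aa'})^2\le Q^{\hG}_{aa'}<\eta m/8<\eta2^r/4 .
\]
So $i$ contributes $2^{-r}\ge1/m$ to $\theta^s_{aa'}$. The indicator matrix of the heavy pairs in $A_{i,s}$ has Frobenius norm at most $\varepsilon m$. All terms of $\Theta$ are nonnegative. Therefore, for any $c>0$, the contribution of $(i,s)$ to $\Theta$ is at least
\[
\frac1m\Big\|\sum_{a\in A_{i,s}}x'_a\Big\|^2-\frac{\varepsilon m+1}m\sum_{a\in A_{i,s}}z_a
\ \ge\ 2c\sum_{a\in A_{i,s}}\langle x_i,x'_a\rangle-c^2mz_i-2\varepsilon\sum_{a\in A_{i,s}}z_a .
\]
Sum over $i$ and $s$, and use \eqref{eq:survive} and \eqref{eq:upward}. With $c=\alpha^2/9600$ we obtain
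\begin{equation}\label{eq:Thetalow}
\Theta\ge\Big(\frac{c\alpha^2}{400}-12c^2-3\varepsilon\Big)\cW-n^{-3}\ge10^{-7}\alpha^4\cW-n^{-3}.
\end{equation}

\medskip\noindent\textbf{Upper bound.}
Since the partition is good,
\[
\Theta\lesssim\varepsilon\cW+\varepsilon^{-1}\sum_s\cE(Z^s)+\sum_{a\in P_1}h_ad_az_a .
\]
If $\rho_r(\ell)\ne0$, then $\ell+3\Lambda\le\sqrt{\eta2^r}$, because $2^r\ge L/2$. In that case $F_\ell(x)=F_\ell(x\wedge\eta2^r)$ by \eqref{eq:F}. As $F_\ell$ is $1$-Lipschitz,
\[
\cE(Z^s)\le\sum_{r,a,a',b,b'}2^{-r}\Big(\tQ^{G,s,r}_{aa'}\wedge\eta2^r-\tQ^{H,s,r}_{bb'}\wedge\eta2^r\Big)^2Z^s_{ab,a'b'} .
\]
Replace both $\tQ$ by $Q$ using Lemma~\ref{lem:typical}(e) and \eqref{eq:pm}, and then apply \eqref{eq:cost}. This gives $\sum_s\cE(Z^s)\lesssim\sqrt\eta\,\cW+n^{-3}$. Next, \eqref{eq:closed} implies $d_az_a\le8\alpha^{-2}\big(\sum_{v\in N_G(a)}z_v+n^{-4}\big)$. By \eqref{eq:hsum}, which also gives $h_a\le n$,
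\[
\sum_{a\in P_1}h_ad_az_a\lesssim\alpha^{-2}(\varepsilon\cW+n^{-2}).
\]
Comparing with \eqref{eq:Thetalow}, we find
\[
\alpha^4\cW\lesssim\big(\alpha^{-2}\varepsilon+\varepsilon^{-1}\sqrt\eta\big)\cW+\alpha^{-2}n^{-2}.
\]
By the choice of $\varepsilon$ and $\eta$, the first term on the right is absorbed by the left side. Thus $\sum_{a\ne b}Z_{ab}\le\cW=O(n^{-2})$. \qed

\section{True Pairs}

This section proves Lemma~\ref{lem:true}. We condition on the union graph $\Gamma=G\vee H$, and assume that it satisfies its bounds in Lemma~\ref{lem:typical}(a),(d). As in \cite{DFW}, conditioning on a union preserves the symmetry between $G$ and $H$. The vectors $(G_e,H_e)$ remain independent, each is exchangeable, and $\PP[G_e\ne H_e\mid\Gamma]\le2\delta$.

\subsection{A Single Codegree}

\begin{lemma}\label{lem:single}
Fix vertices $a,a'$, possibly equal, and weights $\chi_j\in[0,1]$. Let $S^G=\sum_j\chi_jG_{ja}G_{ja'}$, and define $S^H$ and $S^\Gamma$ likewise. Put $x=(S^G-S^H)/\sqrt{S^\Gamma}$, with $0/0=0$. Then
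\[
\E\big[e^{x^2/8}\mid\Gamma\big]\le1+O(\sqrt\delta),\qquad
\PP\big[|\sqrt{S^G}-\sqrt{S^H}|>\zeta\mid\Gamma\big]\lesssim\delta/\zeta^2 .
\]
\end{lemma}

\begin{proof}
The summands of $S^G-S^H$ are independent and symmetric. The $j$-th is bounded by $\chi_j\Gamma_{ja}\Gamma_{ja'}$ and is nonzero with probability at most $4\delta$. So $\E x^2\le4\delta$, and $\PP[|x|\ge u]\le2e^{-u^2/2}$ by Hoeffding's inequality. Therefore
\[
\E e^{x^2/8}-1\le\E\big[x^2e^{x^2/8}\big]\le(\E x^2)^{1/2}\big(\E[x^2e^{x^2/4}]\big)^{1/2}\lesssim\sqrt\delta .
\]
Next, $\E[S^\Gamma-S^G]\le4\delta S^\Gamma$, so $S^G\ge S^\Gamma/4$ with probability $1-O(\delta)$. In that case $|\sqrt{S^G}-\sqrt{S^H}|\le2|x|$, and Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Concentration on Neighborhoods}

Let
\[
\Upsilon_a=\frac1{d_a}\sum_{s:\,a\in U_s}\ \sum_{r=0}^{s+3}2^{-r}\sum_{a'\in U_s\setminus\{a\}}\big(\tQ^{G,s,r}_{aa'}-\tQ^{H,s,r}_{aa'}\big)^2 .
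\]

\begin{lemma}\label{lem:nbhd}
With high probability, for every $v\in[n]$:
\begin{enumerate}[label=(\roman*),itemsep=1pt]
\item the number of $a\in N_\Gamma(v)$ with $G_{va}\ne H_{va}$ or $(a,a)\notin\cM_0$ is $\lesssim\delta\zeta^{-2}d_v+\log n$;
\item $\sum_{a\in N_\Gamma(v)}\Upsilon_a\lesssim\sqrt\delta\,d_v+\log n$;
\item $D(v,v)\le\zeta X_v-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each part applies Corollary~\ref{cor:finner} and Lemma~\ref{lem:single} to a weighted sum. Each term is attached to one or two vertices and depends only on the pairs meeting those vertices. In each case a vertex carries total weight $O(1)$, and hence so does a pair.

For (i), sum the indicators with weight $1$. Each has mean $\lesssim\delta/\zeta^2$.

For (ii), write each term as $x^2$ times the weight $2^{-r}\tQ^{\Gamma,s,r}_{aa'}/d_a$. For $a,a'\in U_s$ the degrees $d_a$ and $d_{a'}$ are comparable. So Lemma~\ref{lem:typical}(d) shows that each vertex carries weight $O(1)$, and that the total weight is $O(d_v)$.

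For (iii), let $N_s=N_\Gamma(v)\cap U_s$, so that $\sum_s|N_s|\le15d_v$. Let $f_s$ be the number of ordered pairs $a\ne a'$ in $N_s$ such that $a$ or $a'$ is counted in (i), or $(a,a)$ and $(a',a')$ are inconsistent. Each pair is counted with probability $\lesssim\delta/\zeta^2$. Giving it the weight $1/|N_s|$, and omitting empty sets $N_s$, we get
\[
\sum_sf_s/|N_s|\lesssim\delta\zeta^{-2}d_v+\log n .
\]
Match to itself each vertex of $N_G(v)\cap W_s\subset N_s$ that is not counted in (i). This shows that $\Delta_s(v,v)\le f_s$. By Cauchy--Schwarz, $D(v,v)^2\lesssim d_v(\delta\zeta^{-2}d_v+\log n)$. Part (iii) follows from the choice of $c_1$ and $c_2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:true}}

Assume the conclusions of Lemmas~\ref{lem:typical} and~\ref{lem:nbhd}, and let
\[
I=\{a:(a,a)\in\cM_0\text{ and }\Upsilon_a\le\eta\}.
\]
By Lemma~\ref{lem:nbhd}(iii), $(a,a)\in\cM$ for all $a\in I$. By parts (i) and (ii), for every $v$,
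\[
\big|N_G(v)\setminus(N_H(v)\cap I)\big|\lesssim\delta\zeta^{-2}d_v+\eta^{-1}\big(\sqrt\delta\,d_v+\log n\big).
\]
By the choice of $c_1$ and $c_2$, the left side is at most $\alpha^2X_v/10$. This is the required bound on $|N_G(v)\cap N_H(v)\cap I|$, and it also gives \eqref{eq:edge} for the identity matching on $I$. Finally, for $a\in I$, Lemma~\ref{lem:typical}(e) gives
\[
\sum_{a'\ne a}\cost(aa,a'a')\lesssim\eta d_a+\Upsilon_ad_a\lesssim\eta X_a .
\]
Since $\eta$ is small, \eqref{eq:cost} holds as well. \qed

\begin{thebibliography}{99}\small
\bibitem{BKNPW} A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.
\bibitem{BvH} A.~S. Bandeira and R.~van Handel. Sharp nonasymptotic bounds on the norm of random matrices with independent entries. \emph{Ann. Probab.} 44, 2016.
\bibitem{BKM} A.~Basu, P.~K. Kothari and S.~Midha. Sharp bounds on ground state energy of the SYK model. arXiv:2607.27185.
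\bibitem{CR} S.~Chai and M.~Z. R\'acz. Efficient graph matching for correlated stochastic block models. arXiv:2412.02661.
\bibitem{CWY} J.~Cheng, Z.~Wang and L.~Ying. Near-quadratic error-free graph matching above Otter's threshold via approximate local tree correlation testing. arXiv:2611.02281.
\bibitem{DDL} J.~Ding, H.~Du and Z.~Li. Low-degree hardness of detection for correlated Erd\H{o}s--R\'enyi graphs. \emph{Ann. Statist.} 53, 2025.
\bibitem{DFW} J.~Ding, Y.~Fei and Y.~Wang. Efficiently matching random inhomogeneous graphs via degree profiles. arXiv:2310.10441.
\bibitem{DL} J.~Ding and Z.~Li. A polynomial-time iterative algorithm for random graph matching with non-vanishing correlation. arXiv:2306.00266.
\bibitem{DMWX} J.~Ding, Z.~Ma, Y.~Wu and J.~Xu. Efficient random graph matching via degree profiles. \emph{Probab. Theory Related Fields} 179, 2021.
\bibitem{FMWX} Z.~Fan, C.~Mao, Y.~Wu and J.~Xu. Spectral graph matching and regularized quadratic relaxations II: Erd\H{o}s--R\'enyi graphs and universality. \emph{Found. Comput. Math.} 23, 2023.
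\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20, 1992.
\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{HJLL} D.~Huang, A.~Jiao, S.~Li and Z.~Li. Graph matching in random geometric graphs I: Efficient algorithms. arXiv:2610.16675.
\bibitem{MRT} C.~Mao, M.~Rudelson and K.~Tikhomirov. Exact matching of random graphs with constant correlation. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{MWXY} C.~Mao, Y.~Wu, J.~Xu and S.~H. Yu. Random graph matching at Otter's threshold via counting chandeliers. In \emph{STOC}, 2023.
\bibitem{MVVW} L.~Massouli\'e, S.~M. Varma, L.~Vassaux and I.~Waldspurger. Phase transition in convex relaxations for graph alignment. arXiv:2606.15581.
\bibitem{RS} M.~Z. R\'acz and A.~Sridhar. Matching correlated inhomogeneous random graphs using the $k$-core estimator. arXiv:2302.05407.
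\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.
\bibitem{YSC} J.~Yang, D.~Shin and H.~W. Chung. Efficient algorithms for exact graph matching on correlated stochastic block models with constant correlation. In \emph{ICML}, 2023.
\bibitem{YG} L.~Yartseva and M.~Grossglauser. On the performance of percolation graph matching. In \emph{ACM Conference on Online Social Networks}, 2013.
\bibitem{ZKRW} Q.~Zhao, S.~E. Karisch, F.~Rendl and H.~Wolkowicz. Semidefinite programming relaxations for the quadratic assignment problem. \emph{J. Comb. Optim.} 2, 1998.
\end{thebibliography}

\appendix
\section{Probabilistic Inequalities}

Let $S$ be a sum of independent $[0,1]$-valued variables with mean $\mu$. The Chernoff bounds state that $\PP[S\ge\mu+x]\le e^{-x^2/(2\mu+x)}$ and $\PP[S\le\mu-x]\le e^{-x^2/(2\mu)}$. They imply $\PP[|\sqrt S-\sqrt\mu|\ge u]\le2e^{-u^2/2}$, and hence
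\begin{equation}\label{eq:sqrt}
\E\exp\big((\sqrt S-\sqrt\mu)^2/4\big)\le3 .
\end{equation}
McDiarmid's inequality states that a function $f$ of independent variables, which changes by at most $b_l$ when the $l$-th variable changes, satisfies $\PP[|f-\E f|\ge x]\le2\exp(-2x^2/\sum b_l^2)$. Hoeffding's inequality is the case of a sum.

\begin{theorem}[Finner \cite{Finner}]
Let $f_1,\dots,f_N\ge0$, where each $f_l$ is a function of a specified subfamily of a finite family of independent variables. Let $w_l\in[0,1]$. Suppose that for each variable, the $w_l$ of the functions using it add up to at most $1$. Then $\E\prod_lf_l^{w_l}\le\prod_l(\E f_l)^{w_l}$.
\end{theorem}

Taking $f_l=e^{U_l}$ and applying Markov's inequality gives the form that we use.

\begin{corollary}\label{cor:finner}
Let $U_1,\dots,U_N$ be functions of subfamilies of a finite independent family, with $\E e^{U_l}\le1+\gamma$. Let $w_l\ge0$, and suppose that each variable is used by functions of total weight at most $w$. Then
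\[
\E\exp\Big(\frac1w\sum_lw_lU_l\Big)\le\exp\Big(\frac\gamma w\sum_lw_l\Big).
\]
In particular, $\sum_lw_lU_l\le\gamma\sum_lw_l+wx$ with probability at least $1-e^{-x}$.
\end{corollary}

\begin{theorem}[Tropp \cite{Tropp}]\label{thm:tropp}
Let $B_l$ be fixed $N\times N$ matrices and let $\sigma_l$ be independent uniform signs. If $\|\sum B_lB_l^{\top}\|\le v$ and $\|\sum B_l^{\top}B_l\|\le v$, then $\PP\big[\|\sum\sigma_lB_l\|\ge x\big]\le2Ne^{-x^2/(2v)}$.
\end{theorem}

\section{Matrices Quadratic in Random Signs}

The following lemma is a quadratic analogue of the bound of Bandeira and van Handel \cite{BvH} for independent entries. Its proof bounds trace moments by the norm of a deterministic operator that adds and removes signs. This point of view is that of the Fock space methods in \cite{BKM,BKNPW}.

\begin{lemma}\label{lem:norm}
Let $A_j$ $(j\in J)$ be finitely many subsets of a finite set $A$, and let $\sigma_{ja}$ $(a\in A_j)$ be independent uniform signs. For distinct $a,a'\in A_j$, let $B_{jaa'}$ be a fixed real $n_a\times n_{a'}$ matrix with $\|B_{jaa'}\|\le\beta_{jaa'}=\beta_{ja'a}\le\beta_j$. For all other triples put $B_{jaa'}=0$ and $\beta_{jaa'}=0$. Let $\theta_{aa'}=\sum_j\beta_{jaa'}^2$, and let $\mathbf B$ be the block matrix with blocks $\sum_j\sigma_{ja}\sigma_{ja'}B_{jaa'}$. Then for every integer $t\ge1$,
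\[
\big(\E\|\mathbf B\|^{2t}\big)^{\frac1{2t}}\lesssim\Big(\sum_an_a\Big)^{\frac1{2t}}\bigg(\max_a\Big(\sum_{a'}\theta_{aa'}\Big)^{1/2}+\Big(t\max_{a,a'}\theta_{aa'}\Big)^{1/2}+\max_j\,(|A_j|+t)\beta_j\bigg).
\]
\end{lemma}

\begin{proof}
Replace $B_{jaa'}$ by $\left(\begin{smallmatrix}0&B_{jaa'}\\ B_{ja'a}^{\top}&0\end{smallmatrix}\right)$. This doubles the dimension, preserves $\|\mathbf B\|$ and the hypotheses, and makes $\mathbf B$ symmetric.

A \emph{state} is a pair $(a,S)$, where $a\in A$ and $S$ is a set of at most $2t$ edges of the bipartite graph $\{ja':a'\in A_j\}$. For distinct $a,a'\in A_j$, allow a move of weight $\beta_{jaa'}$ from $(a,S)$ to $(a',S\triangle\{ja,ja'\})$ whenever both are states. Let $\mathbf K$ be the symmetric matrix of these weights.

Expand $\E\tr\mathbf B^{2t}$ over closed walks $a_0,j_1,a_1,\dots,j_{2t},a_{2t}=a_0$. A walk contributes only if it uses each edge an even number of times, and then it contributes at most $n_{a_0}\prod_l\beta_{j_la_{l-1}a_l}$. Along such a walk, record the set of edges used an odd number of times so far. This set starts and ends empty and never has more than $2t$ elements. Therefore
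\[
\E\|\mathbf B\|^{2t}\le\E\tr\mathbf B^{2t}\le\sum_an_a(\mathbf K^{2t})_{(a,\emptyset),(a,\emptyset)}\le\Big(\sum_an_a\Big)\|\mathbf K\|^{2t}.
\]
We split $\mathbf K$ into four nonnegative matrices, according to which of $ja,ja'$ belong to $S$. Write $\deg_S$ for degrees in $S$.

\emph{Neither edge is in $S$.} Give the move to $(a',S')$ the factor $w=\deg_{S'}(a')\deg_{S'}(j)$. A move of this kind into $(a',S')$ is specified by an edge $ja'\in S'$ and then an edge $ja\in S'$. So the sum of $1/w$ over the moves into a given state is at most $1$. By Cauchy--Schwarz, the squared norm of this part is at most the largest value, over states $(a,S)$, of
\[
\sum_{j,a'}\beta_{jaa'}^2\big(1+\deg_S(a')\big)\big(2+\deg_S(j)\big).
\]
The degrees on each side of $S$ add up to at most $2t$, so this is at most
\[
2\sum_{a'}\theta_{aa'}+4t\max_{a'}\theta_{aa'}+2t\max_j|A_j|\beta_j^2+4t^2\max_j\beta_j^2 .
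\]

\emph{Both edges are in $S$.} This part is the transpose of the previous one.

\emph{Only $ja'$ is in $S$.} This part is symmetric. A move is specified by an edge of $S$, so the row sums, and hence the norm, are at most $2t\max_j\beta_j$.

\emph{Only $ja$ is in $S$.} This part is also symmetric, and it involves only states with $\deg_S(a)\ge1$. Apply the Schur test with the function $(a,S)\mapsto\deg_S(a)$. Its value after a move is $1+\deg_S(a')$. The norm is thus at most the largest value of
\[
\frac1{\deg_S(a)}\sum_{j:\,ja\in S}\beta_j\sum_{a'\in A_j}\big(1+\deg_S(a')\big)\le\max_j\,(|A_j|+2t)\beta_j .
\]
Adding the four bounds proves the lemma.
\end{proof}

\end{document}
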